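# Simultaneous stabilization of linear systems is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether finitely many finite-dimensional linear time-invariant plants with rational coefficients have a common stabilizing controller. This holds for strictly proper single-output plants, with the number of plants, the number of inputs and a bound on the order all fixed. More precisely, the parameter sets on which a polynomial family of such plants is simultaneously stabilizable are exactly the effectively open subsets of $\mathbb R^d$. It follows that the required controller order has no computable bound, that stabilizability thresholds can be uncomputable, and that the optimal cost in decentralized $H^\infty$ control cannot be approximated by any algorithm.

## 1. Introduction

### 1.1 The problem

Let $\overline{\mathbb D}$ be the closed unit disc. Let $\mathcal A$ be the ring of real rational functions of $z$ with no pole in $\overline{\mathbb D}$, and put $\mathcal A_{\mathbb Q}=\mathcal A\cap\mathbb Q(z)$. If $z$ is the unit delay, $\mathcal A$ is the ring of stable causal discrete-time transfer functions. If $z=(s-1)/(s+1)$, it is the ring of stable proper continuous-time transfer functions.

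As in [1, 2], a controller $C\in\mathbb R(z)^{m\times n}$ *stabilizes* a plant $P\in\mathbb R(z)^{n\times m}$ if $\det(I+PC)\ne0$ and

$$
H(P,C)=\begin{bmatrix}(I+PC)^{-1}&-P(I+CP)^{-1}\\ C(I+PC)^{-1}&(I+CP)^{-1}\end{bmatrix}
$$

has entries in $\mathcal A$. The *simultaneous stabilization problem* asks whether finitely many given plants have a common stabilizing controller. The order of the controller is not restricted.

### 1.2 What was known

The factorization approach to control seeks checkable criteria for the existence of a controller. For one plant, Mori and Abe [1], extending work of Sule, gave such criteria over general commutative rings.

The problem for several plants goes back to Saeks and Murray [3] and Vidyasagar and Viswanadham [4]. The case of two plants reduces to the parity interlacing test of Youla, Bongiorno and Lu [5]. Ghosh and Byrnes [6] showed that generic families of at most $\max(m,n)$ plants are simultaneously stabilizable.

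The main negative result is due to Blondel and Gevers [7]; see also [8]. They proved that the problem for three scalar plants is *rationally undecidable*: no fixed finite combination of arithmetic operations, logical operations and sign tests on the coefficients decides it. This does not rule out an algorithm. For example, the condition $t<\pi$ is rationally undecidable, but is easily decided for rational $t$. Individual hard families can also be solved by function theory. The exact threshold of Blondel's Belgian chocolate problem is now known; see Ji, Wang and Yu [9] and the work of Liu discussed there.

For a fixed controller order the problem is decidable by Tarski's theorem, and the static version is NP-hard [10, 11]. Static output feedback stabilization of one plant was recently proved NP-hard [12, 13] and $\exists\mathbb R$-complete [14]. Undecidability results for stability, such as those in [11, 15], concern nonlinear or switched dynamics.

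To my knowledge, it has remained open whether simultaneous stabilization is decidable in Turing's sense.

### 1.3 New results

**Theorem 1.** *There are integers $k,m,r$ for which the following problem is undecidable, and in fact many-one equivalent to the halting problem:*

> *Given $k$ strictly proper plants in $\mathbb Q(s)^{1\times m}$ of McMillan degree at most $r$, is there a proper rational controller that stabilizes all of them?*

*The same holds for causal discrete-time plants, and for plants with one input and $m$ outputs.*

This follows from a complete description of the possible stabilizability regions.

Call $U\subseteq\mathbb R^d$ *effectively open* if it is the union of a computably enumerable collection of open boxes with rational corners.

An *admissible family* with parameter $t\in\mathbb R^d$ is a finite list of plants

$$
P_i(t)=b_i/a_i,\qquad a_i\in\mathcal A_{\mathbb Q}[t],\quad b_i\in\mathcal A_{\mathbb Q}[t]^{1\times m},
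$$

such that, for every $t\in\mathbb R^d$ and every $i$:

- $a_i$ and the entries of $b_i$ have no common zero in $\overline{\mathbb D}$;
- $a_i$ is nonzero at $z=0$ and at $z=1$, and $b_i$ vanishes at $z=1$.

These plants are causal in discrete time and strictly proper in continuous time. The *stabilizability region* of the family is the set of $t$ for which the plants $P_i(t)$ have a common stabilizing controller.

**Theorem 2.** *Let $d\ge1$. A set $U\subseteq\mathbb R^d$ is the stabilizability region of an admissible family if and only if it is effectively open.*

*The family can be computed from a program enumerating boxes whose union is $U$. It can be chosen so that it contains the zero plant, each $a_i$ is affine in $t$, each $b_i$ is independent of $t$, and all but $2d$ of the plants are stable and independent of $t$.*

**Corollary 3.**

1. *No computable function of the input bounds the least order of a common stabilizing controller on the solvable instances of Theorem 1.*
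2. *Some one-parameter admissible family is simultaneously stabilizable exactly when $t<\theta$, where $\theta$ is an uncomputable real number.*
3. *Let $\mathcal R$ be any ring of bounded holomorphic functions on the open disc, with real Taylor coefficients, that contains $\mathcal A$. Simultaneous stabilization of rational plants remains undecidable when controllers are taken over the fraction field of $\mathcal R$ and $H(P,C)$ is required to have entries in $\mathcal R$.*

The construction also applies to decentralized control of a single plant. Let $G=(G_{ij})_{i,j=1,2}$ be a block matrix over $\mathcal A$, mapping disturbances and controls to errors and measurements. Define

$$
\gamma(G)=\inf_K\big\|G_{11}+G_{12}K(I-G_{22}K)^{-1}G_{21}\big\|_\infty ,
$$

where $K$ ranges over *diagonal* rational internally stabilizing controllers. Since $G$ is stable, internal stability means that $K(I-G_{22}K)^{-1}$ exists and has entries in $\mathcal A$.

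**Theorem 4.** *No algorithm, given $G$ over $\mathcal A_{\mathbb Q}$ and the promise that either $\gamma(G)=0$ or $\gamma(G)\ge1$, decides which holds. This remains true for plants of a suitable fixed size and bounded order.*

### 1.4 Method and sources

Simultaneous stabilization amounts to solving linear equations in zero-free functions on the disc. Products of unknowns are not available, and the only nonlinear condition is an open one. So undecidability results for polynomial equations in rational functions, such as Denef's [16], do not apply directly.

We use functions that omit the values $0$ and $1/16$. Where such a function is small, it is very close to $e^{-h}$ with $\operatorname{Re}h>0$. Harnack's inequality for $h$ then yields multiplicative inequalities (Section 4). Near-equality in Harnack's inequality almost determines $h$, and the period $2\pi i$ of the exponential then produces the integers (Section 5).

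The use of the modular function in stabilization comes from the work of Blondel and his coauthors [7, 8]; see also [17]. Building all polynomial inequalities from one geometric relation is in the spirit of Mnëv's universality theorem [18]. Passing from approximate integers to Diophantine equations by a polynomial Lipschitz bound is an idea of Richardson [19].

Besides standard complex analysis and linear systems theory, we use two theorems.

- **Tarski** [20]. The first-order theory of the ordered field $\mathbb R$ is decidable.
- **Davis–Putnam–Robinson–Matiyasevich (DPRM)** [21]. From a program enumerating a set $S\subseteq\mathbb Z^n$, one can compute an integer polynomial $D$ such that $S=\{x\in\mathbb Z^n: D(x,v)=0\text{ for some integer vector }v\}$.

## 2. Realizable sets

Let $\mathcal O$ be the ring of power series in $z$ with real coefficients and radius of convergence greater than $1$. A *positive unit* is an element $u\in\mathcal O$ with no zero in $\overline{\mathbb D}$ and with $u(0)>0$. Such a function is positive on $[-1,1]$. In the uniform norm on $\overline{\mathbb D}$, the positive units form an open subset of $\mathcal O$, and $\mathbb Q[z]$ is dense in $\mathcal O$.

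A *system* consists of unknowns $f_1,\dots,f_N\in\mathcal O$ and finitely many conditions of two kinds:

- linear equations $\sum_j r_jf_j=r_0$, with $r_0,\dots,r_N\in\mathbb Q[z]$;
- requirements that a specified $f_j$ be a positive unit.

By adding an unknown, we can require any $\mathbb Q[z]$-affine combination of unknowns to be a positive unit. We can also require it to vanish at a rational point $p\in(-1,1)$, by setting it equal to $(z-p)g$ with a new unknown $g$.

A set $S\subseteq\mathbb R^d$ is *realizable* if, for some system,

$$
S=\{(f_1(0),\dots,f_d(0)) : (f_1,\dots,f_N)\text{ is a solution}\}.
$$

**Lemma 5.**

*(a) Let $S$ be realizable and let $p\in(-1,1)$ be rational. The condition $(F_1(p),\dots,F_d(p))\in S$ on unknowns $F_j$ can be expressed by a system with auxiliary unknowns.*

*(b) Consider a conjunction of rational affine equations, strict rational affine inequalities, and statements that tuples of rational affine forms belong to realizable sets. The set it defines is realizable, and so are its coordinate projections.*

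*Both constructions are effective.*

*Proof.* (a) Put $\varphi(z)=(z-p)/(1-pz)$. The map $f\mapsto f\circ\varphi$ is an automorphism of $\mathcal O$ that permutes the positive units. Take a system realizing $S$, compose its coefficients with $\varphi$, and clear denominators. Over the solutions of the new system, $(f_1(p),\dots,f_d(p))$ ranges over exactly $S$. Add the conditions $F_j(p)=f_j(p)$.

(b) Represent each real variable as the value at $0$ of an unknown. An affine equation is a vanishing condition at $0$. The half-line $(0,\infty)$ is realized by a single positive unit. So inequalities and membership statements are covered by (a) with $p=0$. For a conjunction, use disjoint sets of auxiliary unknowns. For a projection, regard some unknowns as auxiliary. ∎

We use Lemma 5(b) from now on without comment. Sections 3–5 show that every effectively open set is realizable.

## 3. Functions omitting two values

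Let $\lambda$ be the elliptic modular function, and put

$$
E(h)=\tfrac1{16}\lambda(ih/\pi),\qquad \operatorname{Re}h>0.
$$

We use the following classical facts [22, 23].

**(E1)** $E$ is a holomorphic covering map from the right half-plane onto $\mathbb C\setminus\{0,1/16\}$. It commutes with complex conjugation and maps $(0,\infty)$ strictly decreasingly onto $(0,1/16)$.

**(E2)** $E(h)=\Lambda(e^{-h})$, where $\Lambda$ is holomorphic in the open unit disc and $\Lambda(q)=q+O(q^2)$. In particular $\Lambda$ is injective near $0$, and as $x\to+\infty$,

$$
\log E(x)=-x+O(e^{-x}),\qquad E'(x)/E(x)=-1+O(e^{-x}).
$$

**(E3)** $E(2x)>E(x)^2$ for $x>0$. This follows from Landen's identity on the imaginary axis,

$$
\lambda(2\tau)=\frac{\lambda(\tau)^2}{\big(1+\sqrt{1-\lambda(\tau)}\big)^4}.
$$

Let $\mathcal H=\{h\in\mathcal O:\operatorname{Re}h>0\text{ on }\overline{\mathbb D}\}$.

**Lemma 6.** *For $g\in\mathcal O$, both $g$ and $1-16g$ are positive units if and only if $g=E\circ h$ for some $h\in\mathcal H$.*

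*Proof.* Suppose both are positive units. Then $g$ omits $0$ and $1/16$ on a disc of radius greater than $1$, and $g(0)=E(x)$ for some $x>0$. Lift $g$ through $E$ to a holomorphic map $h$ with $h(0)=x$. The map $z\mapsto\overline{h(\bar z)}$ is a lift with the same initial value, so it equals $h$. Thus $h\in\mathcal H$. The converse is immediate from (E1). ∎

For $-1\le\sigma\le1$, put

$$
\Phi_\sigma(z)=\frac{1-z^2}{1-2\sigma z+z^2}.
$$

Then

$$
\Phi_1(z)=\frac{1+z}{1-z},\qquad \Phi_{-1}(z)=\frac{1-z}{1+z},\qquad \Phi_\sigma(1/3)=\frac4{5-3\sigma}.
$$

Let $h\in\mathcal H$. In Schwarz's integral formula for $h$, pair $e^{i\theta}$ with $e^{-i\theta}$ and set $\sigma=\cos\theta$. This gives

$$
h(z)=\int_{-1}^1\Phi_\sigma(z)\,d\nu(\sigma)\qquad(|z|<1),\tag{1}
$$

where $\nu$ is a positive measure without atoms and of total mass $h(0)$. We obtain Harnack's inequality in the form

$$
\tfrac12h(0)<h(1/3)<2h(0).\tag{2}
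$$

Every pair of positive numbers $h(0),h(1/3)$ satisfying (2) occurs. Indeed, for $x>0$ and $-1<\rho<1$, the function $x(1+\rho z)/(1-\rho z)$ lies in $\mathcal H$, and its values at $0$ and $1/3$ are $x$ and $x(3+\rho)/(3-\rho)$.

## 4. Polynomial inequalities

**Lemma 7.** *The set $\{(x_1,x_2,x_3,x_4)\in(0,\infty)^4:x_1x_2>x_3x_4\}$ is realizable.*

*Proof.* All real variables in this proof are positive.

*Step 1.* Let $R_0$ be the set of $(a,b,c,d)$ such that

$$
a/b=E(x),\qquad c/d=E(y),\qquad \tfrac14<x/y<4
$$

for some $x,y>0$. To realize it, require $u_j$, $v_j$ and $v_j-16u_j$ to be positive units for $j=1,2$, and require

$$
u_1(1/3)=u_2(1/3),\qquad v_1(1/3)=v_2(1/3).
$$

We claim that the values of $(u_1,v_1,u_2,v_2)$ at $0$ range over exactly $R_0$.

Given a solution, Lemma 6 gives $u_j/v_j=E\circ h_j$ with $h_j\in\mathcal H$. Since $E$ is injective on $(0,\infty)$, we have $h_1(1/3)=h_2(1/3)$. By (2), $1/4<h_1(0)/h_2(0)<4$.

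Conversely, take a point of $R_0$. Choose $h_1,h_2\in\mathcal H$ with

$$
h_1(0)=x,\qquad h_2(0)=y,\qquad h_1(1/3)=h_2(1/3)=\sqrt{xy}.
$$

Then $v_1=b^{1-3z}$, $v_2=d^{1-3z}$ and $u_j=v_j\cdot(E\circ h_j)$ give a solution with the required values.

*Step 2.* Define $\psi$ on $(0,1/16)$ by $\psi(E(y))=E(4y)$. By (E3) and (E2),

$$
\psi(r)>r^4,\qquad \lim_{r\to0}\psi(r)/r^4=1.\tag{3}
$$

Let $R_1$ be the set of $(a,b,c,d)$ such that $(a',b,c,d)\in R_0$ for some $a'<a$. It is realizable. Since $E$ is continuous and decreasing,

$$
R_1=\{(a,b,c,d): c/d<1/16,\ \ a/b>\psi(c/d)\}.
$$

*Step 3.* Let $R_2$ be the set of $(a,b,c,d)$ for which there are $m_0,\dots,m_4$ with $m_0=c$, $m_4=d$, and

$$
(a,b,m_{j-1},m_j)\in R_1\qquad(j=1,2,3,4).
$$

This set is realizable and has two properties.

(i) If $(a,b,c,d)\in R_2$, then $a/b>c/d$. To see this, multiply the four inequalities $a/b>(m_{j-1}/m_j)^4$.

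(ii) For each $\kappa>1$, if $a/b=\kappa c/d$ and $c/d$ is sufficiently small, then $(a,b,c,d)\in R_2$. To see this, take the $m_j$ in geometric progression and use the limit in (3).

*Step 4.* We claim that $x_1x_2>x_3x_4$ if and only if there are $T,T'>0$ with

$$
(x_1,T,x_3,T')\in R_2,\qquad (x_2,T',x_4,T)\in R_2.
$$

If $T,T'$ exist, (i) gives $x_1/T>x_3/T'$ and $x_2/T'>x_4/T$. Multiplying gives $x_1x_2>x_3x_4$.

Conversely, put $\kappa=\sqrt{x_1x_2/(x_3x_4)}>1$ and $T'=\kappa x_3T/x_1$. Then

$$
x_1/T=\kappa x_3/T',\qquad x_2/T'=\kappa x_4/T.
$$

For large $T$, (ii) gives both memberships. ∎

**Proposition 8.** *Every set defined by a finite conjunction of strict polynomial inequalities with rational coefficients is realizable, effectively.*

*Proof.* Call $F:(0,\infty)^n\to(0,\infty)$ *good* if the sets

$$
\{(x,y):y>F(x)\}\qquad\text{and}\qquad\{(x,y):0<y<F(x)\}
$$

are both realizable. Coordinates and positive rational constants are good.

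Let $F,G$ be good, and let $*$ denote addition or multiplication. For positive variables,

$$
\begin{aligned}
y>F*G&\iff \exists y_1,y_2:\ y_1>F,\ \ y_2>G,\ \ y>y_1*y_2,\\
y<F*G&\iff \exists y_1,y_2:\ y_1<F,\ \ y_2<G,\ \ y<y_1*y_2.
\end{aligned}
$$

Lemma 7, with one variable set to $1$, realizes both $y>y_1y_2$ and $y<y_1y_2$. So $F*G$ is good. Hence every nonzero polynomial with nonnegative rational coefficients is good.

For an arbitrary rational polynomial $Q$, substitute $x_j=x_j^+-x_j^-$ with $x_j^\pm>0$. Write the result as $F-G$, where $F$ and $G$ are nonzero and have nonnegative coefficients. Then $Q>0$ if and only if $G<y<F$ for some $y$. ∎

## 5. Integers

The next lemma is the central step.

**Lemma 9.** *There are a realizable set $\Gamma\subseteq(0,\infty)\times\mathbb R$ and constants $M,\delta_0>0$ with the following properties.*

*(a) If $(X,W)\in\Gamma$ and $X<\delta_0$, then $|W/X-4\log(1/X)|\le1$, and*

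$$
|W/X-5\pi n|\le MX^{1/4}\tag{4}
$$

*for some integer $n$.*

*(b) For each sufficiently large integer $n$, some $(X_n,W_n)\in\Gamma$ satisfies (4) with that $n$. Moreover, $X_n\to0$.*

*Proof.* Take unknowns $g_1,g_2,w$. Require $g_j$ and $1-16g_j$ to be positive units for $j=1,2$, and impose

$$
g_2-g_1=z(1+4z^2)\,w,\tag{5}
$$

$$
\big(g_1(1/3)-g_2(1/3)^4\big)^2<g_2(1/3)^9.\tag{6}
$$

Condition (6) can be expressed by Proposition 8 and Lemma 5(a). Let $\Gamma$ be the set of pairs $(X,W)=(g_1(0),w(0))$ arising from solutions.

**(a)** Write $g_j=E\circ h_j$ with $h_j\in\mathcal H$. Equation (5) gives $g_1(0)=g_2(0)$. So $h_1(0)=h_2(0)=:x$ and $X=E(x)$. Small $X$ corresponds to large $x$. Put $\eta=e^{-x/4}$. The estimates below hold for $x$ larger than an absolute constant, with absolute implied constants.

By (2), $h_j(1/3)>x/2$. Thus $g_2(1/3)=O(\eta^2)$, and (6) gives

$$
\left|\frac{g_1(1/3)}{g_2(1/3)^4}-1\right|<g_2(1/3)^{1/2}=O(\eta).
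$$

Taking logarithms and using (E2), we get $4h_2(1/3)-h_1(1/3)=O(\eta)$. Equivalently,

$$
\big(2x-h_1(1/3)\big)+4\big(h_2(1/3)-x/2\big)=O(\eta).
$$

Both terms are positive by (2), so each is $O(\eta)$.

Let $\nu_j$ represent $h_j$ as in (1). Each $\nu_j$ has mass $x$. On $[-1,1]$, the function $\sigma\mapsto\Phi_\sigma(1/3)$ increases from $1/2$ to $2$ with derivative at least $3/16$. Therefore

$$
\int(1-\sigma)\,d\nu_1=O(\eta),\qquad \int(1+\sigma)\,d\nu_2=O(\eta).
$$

For $|z|\le1/2$ we have $|1-2\sigma z+z^2|\ge1/4$, because both roots lie on the unit circle. So $\partial_\sigma\Phi_\sigma(z)$ is uniformly bounded there, and

$$
h_1(z)=x\,\frac{1+z}{1-z}+O(\eta),\qquad h_2(z)=x\,\frac{1-z}{1+z}+O(\eta)\qquad(|z|\le1/2).\tag{7}
$$

In particular,

$$
h_1(i/2)=\frac{3+4i}5\,x+O(\eta),\qquad h_2(i/2)=\frac{3-4i}5\,x+O(\eta).
$$

For large $x$, both numbers $e^{-h_j(i/2)}$ lie in a neighbourhood of $0$ on which $\Lambda$ is injective. By (5), $g_1(i/2)=g_2(i/2)$. Hence

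$$
h_1(i/2)-h_2(i/2)=2\pi i n\quad\text{for some }n\in\mathbb Z.\tag{8}
$$

It follows that $4x=5\pi n+O(\eta)$.

Finally, (7) and Cauchy's estimate give $h_1'(0)=2x+O(\eta)$ and $h_2'(0)=-2x+O(\eta)$. Differentiating (5) at $0$ and using (E2),

$$
\frac WX=\frac{E'(x)}{E(x)}\big(h_2'(0)-h_1'(0)\big)=4x+O(\eta).
$$

Since $\log(1/X)=x+O(e^{-x})$ and $\eta=O(X^{1/4})$, this proves (a), with $n$ given by (8).

**(b)** For $n\ge1$ and $0<\rho<1$, put

$$
x=\pi n\,\frac{1+\rho^2/4}{\rho},\qquad h_1(z)=x\,\frac{1+\rho z}{1-\rho z},\qquad h_2(z)=h_1(-z),
$$

and let $g_j=E\circ h_j$. Both $h_j$ lie in $\mathcal H$, so the unit conditions hold.

We have $\operatorname{Im}h_1(i/2)=\pi n$ and $h_2(i/2)=\overline{h_1(i/2)}$. Thus (8) holds with this $n$. So $g_2-g_1$ vanishes at $0$ and $\pm i/2$, and (5) defines an element $w\in\mathcal O$.

As $\rho\to1$, the number $x$ tends to $x_n=5\pi n/4$, and

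$$
g_1(1/3)\to E(2x_n),\qquad g_2(1/3)\to E(x_n/2).
$$

By (E2),

$$
\frac{E(2x_n)}{E(x_n/2)^4}-1=O(e^{-x_n/2}),\qquad E(x_n/2)^{1/2}\sim e^{-x_n/4}.
$$

For large $n$ the limiting values therefore satisfy the strict inequality (6). Choose $\rho$ so close to $1$ that (6) holds and $|x-x_n|<1$. The resulting point $(X_n,W_n)\in\Gamma$ has $X_n\to0$, and the proof of (a) gives (4) with this $n$. ∎

Write $\omega=5\pi$.

**Lemma 10.** *There is a realizable set $Y\subseteq(1,\infty)$ that contains $\omega n$ for all sufficiently large integers $n$, and such that $\operatorname{dist}(y,\omega\mathbb Z)<1/y$ for every $y\in Y$.*

*Proof.* Fix a rational $\delta\in(0,\delta_0)$ so small that, for $0<X<\delta$,

$$
MX^{1/4}<X^{1/6}<1,\qquad 4\log(1/X)>3,\qquad 2X^{1/6}\big(4\log(1/X)+2\big)<1.
$$

Let $Y$ be the set of $y$ for which some $(X,W)\in\Gamma$ satisfies

$$
X<\delta,\qquad (yX-W)^6<X^7.
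$$

This set is realizable by Proposition 8. The last inequality says $|y-W/X|<X^{1/6}$.

By Lemma 9(b), $Y$ contains $\omega n$ for all large $n$. If $y\in Y$, Lemma 9(a) gives $|y-4\log(1/X)|<2$. Thus $y>1$, and $\operatorname{dist}(y,\omega\mathbb Z)<2X^{1/6}<1/y$. ∎

**Lemma 11.** *There is a realizable set $J$ with*

$$
\mathbb Z\times(0,\infty)\ \subseteq\ J\ \subseteq\ \{(s,\varepsilon):\operatorname{dist}(s,\mathbb Z)<\varepsilon\}.
$$

*Proof.* Let $J$ consist of the pairs $(s,\varepsilon)$ for which there are $y_0,y_1,y_2\in Y$ with

$$
10<y_1-y_0<20,\qquad \varepsilon y_j>1+s^2\ \ (j=0,1,2),\qquad \big(y_2-y_0-s(y_1-y_0)\big)^2<\varepsilon^2.
$$

It is realizable by Proposition 8. If $s\in\mathbb Z$ and $\varepsilon>0$, take $y_0=\omega n$, $y_1=\omega(n+1)$ and $y_2=\omega(n+s)$ with $n$ large.

Conversely, let $(s,\varepsilon)\in J$. Then $\varepsilon>0$. By Lemma 10 we can write

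$$
y_j=\omega n_j+e_j,\qquad n_j\in\mathbb Z,\qquad |e_j|<\min\Big(1,\frac{\varepsilon}{1+s^2}\Big).
$$

Then $8<\omega(n_1-n_0)<22$, so $n_1-n_0=1$. Consequently

$$
\omega(n_2-n_0-s)=\big(y_2-y_0-s(y_1-y_0)\big)-(e_2-e_0)+s(e_1-e_0).
$$

The right side has absolute value less than $\varepsilon+2\varepsilon(1+|s|)/(1+s^2)\le5\varepsilon$. Hence $|n_2-n_0-s|<\varepsilon$. ∎

We fix one system realizing $J$ and build it into the algorithm below.

**Proposition 12.** *Every effectively open set $U\subseteq\mathbb R^d$ is realizable. A realizing system can be computed from a program enumerating its boxes.*

*Proof.* Write each enumerated box as $\prod_l(\alpha_l/\gamma,\beta_l/\gamma)$, with $\alpha,\beta\in\mathbb Z^d$ and an integer $\gamma\ge1$. Apply DPRM to the enumerated set of triples $(\alpha,\beta,\gamma)$. We obtain a polynomial $D(s)$ in variables $s=(\alpha,\beta,\gamma,v)$; let $L$ be the number of these variables. Let $F_0,\dots,F_{2d}$ be the polynomials

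$$
1-D(s)^2,\qquad \gamma t_l-\alpha_l,\qquad \beta_l-\gamma t_l\qquad(1\le l\le d).
$$

Then

$$
t\in U\iff \exists s\in\mathbb Z^L:\ F_j(t,s)>0\text{ for all }j.\tag{9}
$$

Expand $F_j(t,s+\xi)-F_j(t,s)$ as a finite sum $\sum_{\mu\ne0}F_{j,\mu}(t,s)\xi^\mu$. Put $G=\sum_{j,\mu}(1+F_{j,\mu}^2)$, summing over the terms that occur. Then

$$
|F_j(t,s+\xi)-F_j(t,s)|\le G(t,s)\|\xi\|_\infty\qquad\text{if }\|\xi\|_\infty\le1.\tag{10}
$$

We claim that $t\in U$ if and only if there are $s\in\mathbb R^L$ and $0<\varepsilon<1$ with

$$
(s_i,\varepsilon)\in J\ \text{ for all }i,\qquad F_j(t,s)>\varepsilon G(t,s)\ \text{ for all }j.\tag{11}
$$

If $t\in U$, take $s$ from (9) and $\varepsilon$ small. Conversely, if (11) holds, there is $s'\in\mathbb Z^L$ with $\|s'-s\|_\infty<\varepsilon$. By (10), $F_j(t,s')>0$ for all $j$. So $t\in U$ by (9).

The conditions (11) are effectively realizable by Proposition 8 and Lemma 11. ∎

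## 6. Proof of Theorem 2

Let $U=\bigcup_nQ_n$ be effectively open, with boxes $Q_n$. We construct an admissible family whose stabilizability region is $U$.

**Step 1: an auxiliary set.** Put

$$
V=\big((1,2)^d\times(0,1)^d\big)\ \cup\ \bigcup_n(Q_n\times Q_n)\ \subseteq\ \mathbb R^{2d}.
$$

This set is effectively open, and

$$
t\in U\iff \exists(\alpha,\beta)\in V:\ \alpha_l<t_l<\beta_l\quad(1\le l\le d).\tag{12}
$$

The first box contributes nothing to (12). It only ensures that $V$ is nonempty.

By Proposition 12 and Lemma 5(a), we can compute a system $\Sigma$, with unknowns $f=(f_1,\dots,f_N)$, over whose solutions $(f_1(1/2),\dots,f_{2d}(1/2))$ ranges over exactly $V$.

**Step 2: solving the linear equations.** Compute the Smith normal form, over $\mathbb Q[z]$, of the coefficient matrix of $\Sigma$. After invertible polynomial changes of equations and unknowns, each equation reads either $d_jf_j'=r_j'$ with $d_j\ne0$, or $0=r_j'$. The remaining unknowns are free.

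Since $\Sigma$ has a solution, the equations of the second kind hold, and each quotient $r_j'/d_j$ lies in $\mathcal O\cap\mathbb Q(z)=\mathcal A_{\mathbb Q}$. So the solutions over $\mathcal O$ of the linear equations are exactly

$$
f=f^0+Bc',
$$

where $f^0$ is a computable vector over $\mathcal A_{\mathbb Q}$, $B$ is a computable matrix over $\mathbb Q[z]$, and $c'$ is an arbitrary vector over $\mathcal O$.

By openness and density, some $c'$ over $\mathbb Q[z]$ also satisfies the unit conditions. We can find one by search, since Tarski's theorem decides whether an element of $\mathcal A_{\mathbb Q}$ is a positive unit. Absorbing it into $f^0$, we may assume that $f^0$ itself solves $\Sigma$.

**Step 3: inserting the parameter.** For $1\le l\le d$, put $\xi_l=t_l-f_l$ and $\xi_{d+l}=f_{d+l}-t_l$. With new free unknowns $e_l\in\mathcal O$, define

$$
v_l=1+4z(1-z)\big(\xi_l-1+(1-2z)e_l\big),\qquad 1\le l\le2d.
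$$

As $e_l$ varies, $v_l$ ranges over all elements of $\mathcal O$ with

$$
v_l(0)=v_l(1)=1,\qquad v_l(1/2)=\xi_l(1/2).
$$

So $v_l$ can be made a positive unit if and only if $\xi_l(1/2)>0$. For sufficiency, take $v_l=\xi_l(1/2)^{4z(1-z)}$.

Collect $c'$ and the $e_l$ into one vector $c\in\mathcal O^m$. List the $f_j$ that $\Sigma$ requires to be positive units, together with all the $v_l$, in the form

$$
a_i+\tilde b_ic,\qquad 1\le i\le k'.
$$

Here $a_i\in\mathcal A_{\mathbb Q}[t]$ is affine in $t$, and $\tilde b_i\in\mathbb Q[z]^{1\times m}$. By (12),

$$
t\in U\iff \exists c\in\mathcal O^m:\ \text{every }a_i+\tilde b_ic\text{ is a positive unit}.\tag{13}
$$

**Step 4: the plants.** Put

$$
b_i=(1-z)\tilde b_i,\qquad P_0=0,\qquad P_i(t)=b_i/a_i\quad(1\le i\le k').
$$

We check that this family is admissible. Clearly $b_i(1)=0$.

If the index $i$ comes from some $f_j$, then $a_i=f_j^0$ is a positive unit. The plant is stable and independent of $t$, and the admissibility conditions hold.

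If $i$ comes from $v_l$, then $a_i=1$ at $z=0$ and $z=1$. The entry of $b_i$ corresponding to $e_l$ vanishes only at $0$, $1/2$ and $1$. So the only possible common zero is $z=1/2$. There $\tilde b_i$ contains, up to sign, the $l$-th row of $B(1/2)$. That row is nonzero, since otherwise the $l$-th coordinate would be constant on the nonempty open set $V$.

Thus the family is admissible and has the form stated in the theorem. Also $a_i(1)>0$ for every $i\ge1$ and every $t$.

**Step 5: the stabilizability region.** Fix $t$. A controller $C$ stabilizes $P_0$ if and only if $C\in\mathcal A^m$. For such $C$, put $\Delta_i=a_i+b_iC$. Then $\Delta_i(1)=a_i(1)>0$, and

$$
H(P_i,C)=\begin{bmatrix}a_i/\Delta_i&-b_i/\Delta_i\\ Ca_i/\Delta_i&I-Cb_i/\Delta_i\end{bmatrix}.\tag{14}
$$

Since $a_i$ and $b_i$ have no common zero in $\overline{\mathbb D}$, this matrix has entries in $\mathcal A$ exactly when $\Delta_i$ has no zero in $\overline{\mathbb D}$. In that case $\Delta_i$ is a positive unit.

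If a common stabilizing controller $C$ exists, then $c=(1-z)C$ satisfies (13), and so $t\in U$.

Conversely, let $t\in U$. By (13), openness and density, there is $c\in\mathbb Q[z]^m$ for which every $u_i=a_i+\tilde b_ic$ is a positive unit. For rational $\varepsilon>0$, put

$$
C=\frac{c}{1-z+\varepsilon}\in\mathcal A_{\mathbb Q}^m.
$$

Then

$$
\Delta_i=\frac{(1-z)u_i+\varepsilon a_i}{1-z+\varepsilon}.
$$

A zero $z\in\overline{\mathbb D}$ of $\Delta_i$ would satisfy

$$
1-z=-\varepsilon\,a_i(z)/u_i(z).\tag{15}
$$

Since $a_i(1)/u_i(1)>0$, there is $\eta>0$ such that $\operatorname{Re}(a_i/u_i)>0$ whenever $|1-z|<\eta$. In that region (15) is impossible, because $\operatorname{Re}(1-z)\ge0$ on $\overline{\mathbb D}$. On the rest of $\overline{\mathbb D}$ it is impossible for small $\varepsilon$, because $a_i/u_i$ is bounded. So $C$ stabilizes all the plants when $\varepsilon$ is small.

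The stabilizability region is therefore $U$, and every step of the construction is effective.

**Step 6: the converse.** Take any admissible family and fix $t$. The fractions $a_i^{-1}b_i$ are left-coprime over the principal ideal domain $\mathcal A$. By the standard coprime factorization criterion [2, Chapter 5], a common stabilizing controller exists if and only if there are $p\in\mathcal A^m$ and $0\ne q\in\mathcal A$ such that no $a_iq+b_ip$ vanishes in $\overline{\mathbb D}$.

By uniform approximation, $p$ and $q$ may be taken over $\mathbb Q[z]$. For each such pair, the set of parameters $t$ for which it works is open. Tarski's theorem decides whether a given rational box lies in this set. Enumerating all pairs and all boxes shows that the stabilizability region is effectively open. ∎

## 7. Proofs of the remaining results

Let $\mathrm{Halt}\subseteq\mathbb N$ be the halting set. Apply Theorem 2 to

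$$
U=\bigcup_{n\in\mathrm{Halt}}\big(n-\tfrac12,\ n+\tfrac12\big).
$$

This gives one fixed family $P_0,P_1(t),\dots,P_{k'}(t)$ such that, for $n\in\mathbb N$,

$$
\text{the plants }P_i(n)\text{ have a common stabilizing controller}\iff n\in\mathrm{Halt}.\tag{16}
$$

Since $P_0=0$, every common stabilizing controller has entries in $\mathcal A$. So it is automatically proper in continuous time and causal in discrete time.

**Proof of Theorem 1.** The plants in (16) have rational coefficients computable from $n$. Their number $k=k'+1$ and their size are fixed, and their McMillan degrees are bounded independently of $n$. So (16) reduces the halting problem to the problem in the theorem, in both continuous and discrete time.

In the other direction, take minimal realizations of the given plants. For each fixed order, the existence of a common stabilizing controller of that order is a first-order statement over $\mathbb R$, and hence decidable. The solvable instances are therefore computably enumerable, so they reduce to the halting problem.

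Finally, $C$ stabilizes $P$ if and only if $C^T$ stabilizes $P^T$ [1, Lemma 4.2]. This gives the single-input statement. ∎

**Proof of Corollary 3.**

(1) A computable bound, combined with the fixed-order test above, would decide the problem in Theorem 1.

(2) The number $\theta=\sum_{n\in\mathrm{Halt}}4^{-n}$ is uncomputable, since its base-4 digits are all $0$ or $1$ and can be recovered from sufficiently accurate approximations. It is the supremum of a computable increasing sequence of rationals. So $(-\infty,\theta)$ is effectively open, and Theorem 2 applies.

(3) It suffices to show that (16) is unchanged over $\mathcal R$. A controller that stabilizes over $\mathcal A$ also stabilizes over $\mathcal R$.

Conversely, suppose that $C$ stabilizes all the plants over $\mathcal R$. The zero plant forces $C\in\mathcal R^m$. Formula (14) and a Bézout identity for $a_i,b_i$ over $\mathcal A$ show that $1/\Delta_i\in\mathcal R$. Hence $|\Delta_i|$ is bounded below by a positive constant on the open disc. As $\rho\uparrow1$,

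$$
a_i(z)+b_i(z)C(\rho z)-\Delta_i(\rho z)\longrightarrow0
$$

uniformly on $\overline{\mathbb D}$, because $C$ is bounded and $a_i,b_i$ are uniformly continuous. So for $\rho$ close to $1$, none of the functions $a_i(z)+b_i(z)C(\rho z)$ vanishes on $\overline{\mathbb D}$. A Taylor polynomial of $C(\rho z)$ of sufficiently high degree is then a common stabilizing controller over $\mathcal A$. ∎

**Proof of Theorem 4.** Use the data $a_i,b_i$ of (16) at $t=n$. Define a plant $G$ with a scalar disturbance $w$, controls $u_1,\dots,u_{m+k'}$, measurements $y_1,\dots,y_{m+k'}$ and errors $e_1,\dots,e_{k'}$ by

$$
\begin{aligned}
y_j&=w &&(1\le j\le m),\\
y_{m+i}&=a_iw+\sum_{j=1}^m b_{ij}u_j &&(1\le i\le k'),\\
e_i&=w-u_{m+i} &&(1\le i\le k').
\end{aligned}
$$

This plant has entries in $\mathcal A_{\mathbb Q}$, fixed size and bounded order.

Let $K=\operatorname{diag}(C_1,\dots,C_m,F_1,\dots,F_{k'})$. We have $(G_{22}K)^2=0$, so

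$$
K(I-G_{22}K)^{-1}=K+KG_{22}K.
$$

This matrix is triangular and has the same diagonal as $K$. Thus $K$ is internally stabilizing exactly when all $C_j$ and $F_i$ lie in $\mathcal A$. With $C=(C_1,\dots,C_m)^T$, the closed-loop transfer function from $w$ to $e_i$ is

$$
1-F_i\Delta_i,\qquad \Delta_i=a_i+b_iC.
$$

If $n\in\mathrm{Halt}$, choose $C$ so that every $\Delta_i$ is a unit of $\mathcal A$, and put $F_i=1/\Delta_i$. The closed-loop transfer matrix is zero, so $\gamma(G)=0$.

If $n\notin\mathrm{Halt}$, then for every $C\in\mathcal A^m$ some $\Delta_i$ vanishes at a point of $\overline{\mathbb D}$. At that point $1-F_i\Delta_i=1$. By the maximum principle, the closed-loop $H^\infty$ norm is at least $1$. So $\gamma(G)\ge1$. ∎

## 8. What remains open

The constants in Theorem 1 come from a Diophantine description of the halting set, and I have not estimated them. The proof uses many inputs (or many outputs) and many plants, so it does not settle decidability for three scalar plants. The continuous-time plants are strictly proper, but the discrete-time plants have direct feedthrough, so the strictly causal discrete-time case is not covered. Finally, the construction uses exact interpolation conditions and makes no claim about generic plants.
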